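\documentclass[12pt]{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage{fullpage}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\spe}{sp}
\DeclareMathOperator{\ord}{ord}
\let\H\relax
\DeclareMathOperator{\H}{H}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Gc}{\mathcal{G}}
\newcommand{\Xc}{\mathcal{X}}
\newcommand{\Yc}{\mathcal{Y}}
\newcommand{\Afr}{\mathfrak{A}}
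\newcommand{\Bfr}{\mathfrak{B}}
\newcommand{\Kfr}{\mathfrak{K}}
\newcommand{\Lfr}{\mathfrak{L}}
\newcommand{\cfr}{\mathfrak{c}}
\newcommand{\hfr}{\mathfrak{h}}
\newcommand{\tfr}{\mathfrak{t}}
\newcommand{\KM}{\mathrm{K}^{\mathrm M}}
\newcommand{\km}{\mathrm{k}}

\begin{document}
\title{Commutator Subgroups of Galois Groups of Fields:\\ the Case of Positive Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a field of characteristic $p>0$ which contains all $\ell$-power roots of unity for a prime $\ell\neq p$, and let $\Gc_K$ be its maximal pro-$\ell$ Galois group.
Bogomolov's freeness conjecture predicts that the commutator subgroup of $\Gc_K$ is a free pro-$\ell$ group.
We prove that if $\Gc_K$ has finite cohomological dimension $m\geq 2$, then its commutator subgroup has cohomological dimension at most $m-1$.
This proves the conjecture for function fields of surfaces over every algebraically closed field of characteristic $p$.
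For function fields of dimension $m$, it shows that the $(m-1)$-st derived subgroup of $\Gc_K$ is free.
The proof lifts norms in Milnor K-theory to a complex of polylogarithmic symbols, and uses Frobenius to bound the cohomology of this complex.
\end{abstract}

\maketitle

\section{Introduction}

The maximal pro-$\ell$ Galois group of a field is a very large object, yet the part of it which reflects the arithmetic of the field seems to lie close to its abelianization.
Kummer theory describes the abelianization.
{\sc Topaz} \cite{Top} used the Merkurjev-Suslin theorem to describe the next layer of the central descending series, by explicit functions built from the pairs $(x,1-x)$.
These two layers make up the abelian-by-central quotient.

A great deal can be recovered from this quotient.
By {\sc Chebolu-Efrat-Min\'a\v{c}} \cite{CEM}, it determines the Galois cohomology ring.
{\sc Bogomolov} \cite{Bog91} proposed that, for a function field of dimension $\geq 2$ over an algebraically closed field, it determines the field up to inseparable extensions.
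Over $\overline\F_p$ this was proved by {\sc Bogomolov-Tschinkel} and by {\sc Pop} (see \cite{BT}, \cite{Pop}), and the general case is the subject of the recent preprints \cite{OAI}.

There is a complementary expectation, namely that what lies below the abelianization satisfies no relations at all.
The \emph{freeness conjecture} of {\sc Bogomolov} \cite{Bog95}, in its form for maximal pro-$\ell$ quotients, asserts that the commutator subgroup is a \emph{free} pro-$\ell$ group whenever the field contains an algebraically closed subfield.
{\sc Positselski} \cite{Pos} extended it to a larger class of fields, including those which merely contain $\mu_{\ell^\infty}$.
He also related it to Koszul properties of Milnor K-theory, and to a parallel conjecture of {\sc Goncharov} \cite{Gon94} on the motivic Lie algebra.
The difficulty is easy to locate.
By the norm residue theorem, adjoining the $\ell$-power roots of all elements kills the higher cohomology of the field one starts with.
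However, the larger field has new cohomology classes, and one must show that these vanish as well.

The conjecture is immediate in cohomological dimension one.
{\sc Quadrelli-Weigel} \cite{QW} proved it for groups of elementary type.
It therefore holds for finitely generated Galois groups, by the recent proof of the elementary type conjecture by {\sc Pstragowski} \cite{Pst}.
See also {\sc Feuerpfeil} \cite{Feu} for cohomological criteria.
The Galois groups of function fields, for which the conjecture was made, are not finitely generated.
We know of no published case of the conjecture among function fields of dimension $\geq 2$, nor of a proof that any term of the derived series is free for such a field.

In this note we show that, in positive characteristic, \emph{each step of the derived series lowers the cohomological dimension}, until a free group is reached.
This settles the conjecture for surfaces.
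In every dimension, it shows that the Galois group is an extension of a solvable group by a free one.
We do not prove the full conjecture in dimension $\geq 3$, and we prove no case of it in characteristic $0$; Remark \ref{rem:limits} explains where the argument stops.

\subsection{Notation and the Main Theorem}

We fix a prime $\ell$.
For a field $K$, we write $K(\ell)$ for its maximal pro-$\ell$ Galois extension and $\Gc_K:=\Gal(K(\ell)|K)$.
Subgroups of profinite groups are closed, and functions on them are continuous.
The derived series of $\Gc_K$ corresponds to a tower of fields $K=K_0\subset K_1\subset\cdots$.
If $\mu_{\ell^\infty}\subset K$, then $K_{i+1}$ is obtained from $K_i$ by adjoining all $\ell$-power roots of all its elements.

\begin{theorem}[Main Theorem]
\label{thm:main}
Let $K$ be a field of characteristic $p>0$, with $p\neq\ell$ and $\mu_{\ell^\infty}\subset K$.
Let $m\geq 2$ be an integer such that $\cd\Gc_K\leq m$.
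Then
\[ \cd\,[\Gc_K,\Gc_K]\leq m-1. \]
\end{theorem}

Pro-$\ell$ groups of cohomological dimension $\leq1$ are free, so we obtain the following.

\begin{corollary}[see Theorem \ref{thm:function-fields}]
\label{cor:intro}
Let $K$ have transcendence degree $m\geq 2$ over an algebraically closed field of characteristic $p>0$, with $p\neq\ell$.
Then the $(m-1)$-st derived subgroup of $\Gc_K$ is a free pro-$\ell$ group.
In particular, Bogomolov's freeness conjecture holds for $K$ if $m=2$.
\end{corollary}

The proof uses a Lie coalgebra $\Lfr$ of polylogarithmic symbols, defined in \S\ref{sec:symbols}, whose weight two part consists of the relations $x\wedge(1-x)$ underlying \cite{Top}.
In \S\ref{sec:frobenius} we show that $\Lfr$ is cofree modulo weight one, up to torsion which is bounded in each weight.
In \S\ref{sec:norms} we lift norms from Kummer extensions to cochains of $\Lfr$.
In the top cohomological degree, every class is such a norm and the relevant groups are divisible, so bounded torsion does no harm.
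This gives Theorem \ref{thm:main} in \S\ref{sec:galois}.

Throughout, $\Lambda:=\Z_{(\ell)}$ and $\D:=\Q/\Lambda=\Q_\ell/\Z_\ell$, and unmarked tensor products are over $\Lambda$.
We let $\km_j$ be the quotient of $\KM_j(K)\otimes_\Z\Lambda$ by its torsion, and we put $M:=\km_1$.
The class of $x\in K^\times$ in $M$ is written $[x]$, and $[0]:=0$.
Note that $[-x]=[x]$ and $\km_j\otimes\D=\KM_j(K)\otimes_\Z\D$.

\subsection*{Attributions}
Theorem \ref{thm:cofree} is an analogue for symbols of Goncharov's conjecture \cite{Gon94}.
The polylogarithms used in its proof, and the idea of separating their weights by a Vandermonde argument, go back to {\sc Charlton-Gangl-Radchenko-Rudenko} \cite{CGRR}, who extract roots where we use Frobenius.
That Chern classes should be expressible through hyperplane arrangements is an idea of {\sc Beilinson-MacPherson-Schechtman} \cite{BMS} and of Goncharov; see {\sc Kupers-Rudenko-Sierra} \cite{KRS} for recent work connecting polylogarithms with general linear groups.
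Our use of norms in Kummer towers is modelled on the cyclotomic elements of {\sc Soul\'e} \cite{Sou}.

\section{The Lie Coalgebra of Symbols}
\label{sec:symbols}

\subsection{Recalling Facts about Lie Coalgebras}

By a Lie coalgebra we mean a flat module $\Afr=\bigoplus_{n\geq1}\Afr_n$, graded by \emph{weight}, with a homogeneous map $\delta:\Afr\to\bigwedge^2\Afr$ whose extension to a derivation $d$ of $C(\Afr):=\bigwedge^*\Afr$ has square zero.
The ground ring will be $\Q$, $\Lambda$ or $\Lambda/\ell^B$.
Over the last of these, flat modules are free.
The part of $C(\Afr)$ of weight $n$ is denoted $C(\Afr)_n$.

For a free module $N$, let $\cfr(N)$ be the cofree Lie coalgebra on $N$.
In finite rank it is the graded dual of the free Lie algebra on the dual of $N$, and in general it is the union of these.
Over $\Lambda$ it is spanned by the nonempty words in a basis of $N$, modulo shuffle products and torsion, with $\delta w=\sum_{w=w'w''}w'\wedge w''$.
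The cohomology of $C(\cfr(N))$ consists of the ground ring in degree $0$ and $N$ in degree $1$.

Two $\Lambda$-submodules of a $\Q$-vector space are \emph{commensurable} if each contains a nonzero integer multiple of the other.
If two complexes are commensurable, then multiplication by some nonzero integer on either one factors through the other.
This remains true, with the same integer, after tensoring with any module.

\begin{lemma}
\label{lem:shapiro}
Let $\Afr\to\Bfr$ be a surjection of Lie coalgebras over $\Lambda/\ell^B$, and let $j\geq1$.
If an integer $\kappa$ kills $\H^j(C(\Afr))$ in weights $\leq n$, then $\kappa^n$ kills $\H^j(C(\Bfr)_n)$.
\end{lemma}
\begin{proof}
Suppose first that the ranks are finite, so that the surjection is dual to a split inclusion of graded Lie algebras.
By Poincar\'e-Birkhoff-Witt and Shapiro's lemma, the cohomology of the subalgebra is the cohomology of the larger algebra with values in a coinduced module $N=\bigoplus_{i\geq0}N_i$, with each $N_i$ free.
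The filtration of $N$ by weight has trivial quotients.
Hence $\H^j(C(\Bfr)_n)$ is filtered by subquotients of $\H^j(C(\Afr)_{n-i})\otimes N_i$ for $0\leq i<n$.

In general, choose a homogeneous basis of $\Afr$ which contains a basis of the kernel.
Since $\delta$ involves only lower weights, any finite set of basis vectors lies in a finite set spanning a subcoalgebra.
So the surjection is a filtered union of surjections of finite rank.
The limit of the coinduced modules is flat, and the same filtration applies.
\end{proof}

\subsection{Symbols of Configurations}

For a finite set $S$, let $\tfr_S$ be the Drinfeld-Kohno Lie algebra over $\Lambda$.
It has generators $t_{ab}=t_{ba}$ of weight one, for $a\neq b$ in $S$, and relations $[t_{ab},t_{ac}+t_{bc}]=0=[t_{ab},t_{cc'}]$ for distinct indices.
We use three standard facts (see \cite{Fre}, \S10.1).
\begin{enumerate}
\item[(T1)] If $b\notin S$, then $\tfr_{S\cup\{b\}}$ is the semidirect product of $\tfr_S$ with an ideal which is the free Lie algebra on the $t_{ab}$, $a\in S$.
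\item[(T2)] The sum $z_S$ of all generators is central.
\item[(T3)] A surjection $f:S\to S'$ gives a homomorphism $\tfr_{S'}\times\prod_{c\in S'}\tfr_{f^{-1}(c)}\to\tfr_S$.
It is the evident map on each $\tfr_{f^{-1}(c)}$, and it sends $t_{cc'}$ to the sum of the $t_{ab}$ with $f(a)=c$ and $f(b)=c'$.
\end{enumerate}

Let $N$ be a torsion-free $\Lambda$-module, and put $N^*:=\Hom(N,\Q)$.
An element of $\cfr(N\otimes\Q)$ is determined by the linear form it defines on the free Lie algebra $\Lie(N^*)$.
A symmetric family of elements $m_{ab}\in N$ defines a homomorphism
\[ \theta_S:\Lie(N^*)\to\tfr_S\otimes\Q,\qquad \sigma\mapsto\sum_{\{a,b\}}\sigma(m_{ab})\,t_{ab}. \]
It is dual to a morphism from the graded $\Lambda$-dual of $\tfr_S$ to $\cfr(N\otimes\Q)$.
We call the elements of the image the \emph{symbols} of the family.

Now let $K$ be any field.
We define $\Lfr\subset\cfr(M\otimes\Q)$ to be the $\Lambda$-span of the symbols of all finite subsets $S\subset K$, with $m_{ab}=[a-b]$.
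This is a Lie coalgebra with $\Lfr_1=M$.
We put
\[ C:=C(\Lfr),\qquad \Kfr:=\Lfr/\Lfr_1. \]
The weight two part of $\tfr_S$ has a basis indexed by the triples $\{a,b,c\}$.
The dual basis element has cobracket $\pm[x]\wedge[1-x]$, where $x=(a-b)/(a-c)$.
Hence there is a homomorphism of algebras
\[ \pi:C\to\km_* \]
which is the identity on $M$, kills $\Lfr_n$ for $n\geq2$, and satisfies $\pi\circ d=0$.

\section{Frobenius and Cofreeness}
\label{sec:frobenius}

In this section $K$ has characteristic $p>0$.
Let $Y$ be the commutative semigroup $K^\times\times\Z_{>0}$.
For a word $w=(x_1,n_1)\cdots(x_k,n_k)$ in $Y$, put $|w|:=\sum n_i$, and let $\varphi w$ be obtained by replacing each $x_i$ by $x_i^p$.
The quasi-shuffle product of words has the empty word as unit, and for $y,y'\in Y$ it satisfies
\[ yv*y'w=y(v*y'w)+y'(yv*w)+(y\cdot y')(v*w). \]
The following proposition is a calculation with iterated integrals, which we carry out in Appendix \ref{sec:appendix}.

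\begin{proposition}
\label{prop:Z}
There are elements $Z_e(w)\in\Kfr_{|w|+e}$, for $e\geq1$ and $w$ a nonempty word, with the following properties.
Extend $Z_e$ linearly, and let $\Kfr^{(e)}$ be its image.
\begin{enumerate}
\item $\Kfr=\sum_{e\geq1}\Kfr^{(e)}$.
\item $Z_e(v*w)=0$ for nonempty words $v,w$.
\item Modulo $\Kfr^{(e)}\wedge\Kfr$, one has $\delta Z_e(w)\equiv\sum Z_{e'}(w')\wedge Z_{e''}(w'')$.
The sum is over $w=w'w''$ and $e=e'+e''$, with $w',w''$ nonempty and $e',e''\geq1$.
\item $Z_e(\varphi w)=p^{|w|+e}Z_e(w)$.
\end{enumerate}
\end{proposition}

\begin{theorem}
\label{thm:cofree}
For all $n\geq1$ and $j\geq2$, the group $\H^j(C(\Kfr)_n\otimes\D)$ has finite exponent.
\end{theorem}
\begin{proof}
We first study a model in which (3) holds exactly.
We then rescale $\Kfr$ so that the error in (3) becomes $\ell$-adically small.

\emph{Step 1: the model.}
Let $\cfr=\bigoplus_b\cfr_b$ be the cofree Lie coalgebra over $\Lambda$ on the set $Y$, graded by $b=|w|$.
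For $b,e\geq1$, let $\Afr_{b,e}$ be the quotient of $\cfr_b/(\varphi-p^{b+e})\cfr_b$ by its torsion, and let $w_e$ be the class of $w$.
Then $\Afr:=\bigoplus\Afr_{b,e}$ is a Lie coalgebra, with $\Afr_{b,e}$ in weight $b+e$ and $\delta w_e=\sum w'_{e'}\wedge w''_{e''}$ summed as in (3).
We claim that some integer $\kappa\neq0$ kills $\H^j(C(\Afr)/\ell^B)$ in weights $\leq n$, for all $B$.

Let $\Afr'':=\bigoplus_{e\leq nb}\Afr_{b,e}$.
This is a quotient Lie coalgebra of $\Afr$, and it agrees with $\Afr$ in weights $\leq n$.
Grade it by $b$ alone.
The map $\cfr\to\Afr''$ given by $w\mapsto\sum_e w_e$ is a morphism; let $\Afr'$ be its image.
By Lemma \ref{lem:shapiro} applied to $\cfr\to\Afr'$, we have $\H^j(C(\Afr')/\ell^B)=0$ for all $B$.
Now apply the map $\cfr_b\to\Afr''_b$ to $\prod_{e'\neq e}(\varphi-p^{b+e'})w$, where $1\leq e'\leq nb$.
The result is $\prod_{e'\neq e}(p^{b+e}-p^{b+e'})\,w_e$.
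Thus $\Afr'_b$ and $\Afr''_b$ are commensurable for each $b$.
The same then holds for $C(\Afr')$ and $C(\Afr'')$ in the range $b\leq n$, and the claim follows.

\emph{Step 2: rescaling.}
From now on we discard all weights $>n$.
By \cite{Hof}, there is an isomorphism of Hopf algebras $\exp$ from the rational shuffle algebra on $Y$ to the rational quasi-shuffle algebra, both with the deconcatenation coproduct.
It sends $w$ to the sum of the words obtained by multiplying out consecutive blocks, of lengths $i_1,\dots,i_s$, with coefficient $1/(i_1!\cdots i_s!)$.
Its inverse has the same form, with coefficients $\pm1/(i_1\cdots i_s)$.
Both maps commute with $\varphi$, and their denominators divide $n!$ in our range.

Choose $B$ with $\ell^B\nmid\kappa^n$, and then $A$ with $\ell^A\in\ell^B(n!)^3\Lambda$.
By (2) and (4), there is a well-defined map
\[ \zeta:\Afr\to\Kfr\otimes\Q,\qquad \zeta(w_e):=\ell^{-Ae}Z_e(\exp w). \]
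Let $\Kfr^+$ be its image.
We have $\ell^{-Ae}\Kfr^{(e)}\subset(n!)^{-1}\Kfr^+$.
Since $e\geq1$ in (1), this gives $\Kfr\subset\ell^A(n!)^{-1}\Kfr^+$.
Also $\ell^{An}n!\,\Kfr^+\subset\Kfr$, so $\Kfr^+$ is commensurable with $\Kfr$.
By (3),
\[ \delta\zeta(w_e)-(\zeta\wedge\zeta)(\delta w_e)\ \in\ (n!)^{-1}\ell^{-Ae}\Kfr^{(e)}\wedge\Kfr\ \subset\ \ell^B\textstyle\bigwedge^2\Kfr^+. \]
Therefore $\Kfr^+$ is a Lie coalgebra, and $\zeta$ induces a surjection of Lie coalgebras $\Afr/\ell^B\to\Kfr^+/\ell^B$.

\emph{Step 3: conclusion.}
By Lemma \ref{lem:shapiro}, the group $\H^j(C(\Kfr^+)_n/\ell^B)$ is killed by $\kappa^n$, hence by $\ell^{B-1}$.
It maps onto the $\ell^B$-torsion of $\H^j(C(\Kfr^+)_n\otimes\D)$.
So this last group, which is $\ell$-primary torsion, has no element of order $\ell^B$, and is killed by $\ell^{B-1}$.
The theorem follows, since $C(\Kfr^+)_n$ and $C(\Kfr)_n$ are commensurable.
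\end{proof}

\section{Norms and Characteristic Classes}
\label{sec:norms}

In this section $K$ is an arbitrary field.
If $u\in K^\times$ has a $q$-th root in $E$, then the projection formula shows that $[u]$ annihilates norms from $E$ modulo $q$.
We need a refinement of this fact in the algebra $C$, to all orders.

\begin{theorem}
\label{thm:norms}
Let $u\in K^\times$ and let $q$ be a power of $\ell$.
Let $E|K$ be a finite separable extension containing a $q$-th root $\beta_0$ of $u$, and let $\beta_1,\dots,\beta_m\in E^\times$.
Then there are elements $c_i\in C$ of degree $m$ and weight $m+i$, for $i\geq0$, such that:
\begin{enumerate}
\item $dc_0=0$, and $dc_i\equiv-(m+i)\,[u]\,c_{i-1}\pmod q$ for $i\geq1$.
\item $\pi(c_0)=\pm m!\cdot N_{E|K}\{\beta_1,\dots,\beta_m\}$.
\end{enumerate}
\end{theorem}

We will extract the $c_i$ from an equivariant Euler class of the $K$-vector space $E$.
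To define this class with values in $C$, we build a complex which plays the role of the cohomology of a vector space stratified by its linear subspaces.

\subsection{Symbols with Linear Arguments}

Let $W$ be a finite-dimensional $K$-vector space.
Let $M_W$ be the $\Lambda$-module generated by $M$ and elements $[v]$, for $0\neq v\in W$, subject to $[xv]=[x]+[v]$ for $x\in K^\times$.
The quotient $M_W/M$ is free on the set of lines $H\subset W$, and we write $\ord_H\in M_W^*$ for the coefficient of $H$.
Let $\Lfr_W\subset\cfr(M_W\otimes\Q)$ be spanned by $\Lfr$ and the symbols of all finite subsets $S\subset W$, with $m_{ab}=[a-b]$.

For a subspace $U\subset W$, define
\[ \spe_U:M_W\to M_U\oplus_M M_{W/U} \]
as follows: it is the identity on $M$, and it sends $[v]$ to $[v]\in M_U$ if $v\in U$, and to $[\bar v]\in M_{W/U}$ otherwise.
It carries $\Lfr_W$ into $\Lfr_U+\Lfr_{W/U}$.
Indeed, for $S\subset W$, the homomorphism $\theta_S\circ\spe_U^*$ factors through the map (T3) for the projection of $S$ to $W/U$, and the fibers of this projection are translates of subsets of $U$.

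\begin{lemma}
\label{lem:fibration}
Let $W'\subset W$ be a hyperplane, and put $N:=M_W/M_{W'}$.
Then the projection induces an isomorphism $\Lfr_W/\Lfr_{W'}\cong\cfr(N)$.
\end{lemma}
\begin{proof}
The image of $\Lfr_W$ lies in the lattice $\cfr(N)$, because the maps $\theta_S$ are integral on $\Hom(N,\Lambda)$.
Fix $v\notin W'$.
Then $N$ has the basis $[v-a]$, $a\in W'$.
Applying (T1) to the sets $S\cup\{v\}$ with $S\subset W'$ shows that the image is all of $\cfr(N)$.

For each line $H\not\subset W'$, choose a generator $v_H$.
Let $\rho_H:M_W\to M_{W'}$ be $\spe_H$, followed by $[v_H]\mapsto0$ and the identification $W/H=W'$.
This is a retraction, and it carries $\Lfr_W$ into $\Lfr_{W'}$.
Fix one of these retractions, $\rho$.

Let $\lambda\in\Lfr_W$ map to zero in $\cfr(N)$.
Then $\lambda-\rho\lambda$ vanishes on $\Lie(N^*)$ and on $\Lie(\rho^*M_{W'}^*)$.
It factors through a finite product $\theta$ of maps $\theta_S$.
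Since $M_W^*=N^*\oplus\rho^*M_{W'}^*$, we get $\lambda=\rho\lambda\in\Lfr_{W'}$ once we know that $\theta(\Lie(N^*))$ is an ideal in the image of $\theta$.
This subalgebra is generated by the $\theta(\ord_H)$ with $H\not\subset W'$.
Let $\sigma\in M_W^*$, and put $\sigma':=\sigma\circ\rho_H$.
For $S\subset W$, the element $\theta_S(\sigma')$ lies in the image of the map (T3) for the projection to $W/H$, while $\theta_S(\ord_H)$ is the sum of the central elements (T2) of the fibers.
For $S\subset K$, we have $\theta_S(\ord_H)=0$.
So $\theta(\sigma')$ commutes with $\theta(\ord_H)$.
As $\sigma-\sigma'\in N^*$, it follows that $[\theta(\sigma),\theta(\ord_H)]\in\theta(\Lie(N^*))$.
\end{proof}

Put $\hfr_W:=\Lfr_W/\Lfr$ and $C_W:=C(\Lfr_W)$, and define
\[ \bar C_W:=C_W\Big/\sum_{U\subsetneq W}C_U. \]
By Lemma \ref{lem:fibration} and induction, $\hfr_W$ is free and embeds in $\cfr(M_W/M)$.
In particular $\Lfr_U+\Lfr_{W/U}$ is the amalgamated sum over $\Lfr$, so $\spe_U$ induces a homomorphism $C_W\to C_U\otimes_C C_{W/U}$.

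\begin{lemma}
\label{lem:support}
Let $r=\dim W$.
\begin{enumerate}
\item As a graded $C$-module, $C_W$ is a direct sum of free submodules indexed by the subspaces of $W$, in such a way that each $C_U$ is the sum of those indexed by subspaces of $U$.
\item The cohomology $\St(W)$ of $\bar C_W\otimes_C\Lambda$ is concentrated in degree $r$ and weight $r$.
For any complete flag $W_\bullet$, it has a basis consisting of the products $[v_1]\cdots[v_r]$, where $Kv_i$ runs over the lines in $W_i$ not contained in $W_{i-1}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Grade $\cfr(M_W/M)$ by subspaces, assigning to a word the span of its letters.
The projector which kills all letters not contained in $U$ maps $\hfr_W$ onto $\hfr_U$, as one sees from $\spe_U$.
By M\"obius inversion, $\hfr_W$ is a graded submodule, and $\hfr_U$ is the sum of its components indexed by subspaces of $U$.
Composing retractions as above gives a retraction $\Lfr_W\to\Lfr$, which splits all the $\Lfr_U$ simultaneously.
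Hence $C_W\cong C\otimes\bigwedge^*\hfr_W$ compatibly with the $C_U$, which proves (1).
It also shows that $\bar C_W\otimes_C\Lambda$ is the summand of the complex $C(\hfr_W)$ indexed by $W$.

With $W'$ and $N$ as in Lemma \ref{lem:fibration}, the multiplication map $C(\hfr_{W'})\otimes(\Lambda\oplus N)\to C(\hfr_W)$ is a quasi-isomorphism.
To see this, filter by the weight in $C(\hfr_{W'})$ and use the cohomology of $\cfr(N)$.
By induction, the cohomology of $C(\hfr_W)$ has a basis of products with at most one factor from each step of the flag.
The products whose factors span $W$ are those listed in (2).
\end{proof}

\subsection{The Complex of Flags}

The map $\spe_U$ carries $C_{W'}$ into $C_{W'\cap U}\otimes_C C_{(W'+U)/U}$ for any $W'\subset W$.
So it induces maps of complexes
\[ \Delta_U:C_W\to\bar C_U\otimes_C C_{W/U},\qquad \Delta_U:\bar C_W\to\bar C_U\otimes_C\bar C_{W/U}, \]
and these are coassociative.
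A given element comes from finitely many sets $S$.
It is killed by $\Delta_U$ unless $U$ is spanned by differences of elements of these sets, so only finitely many $U$ contribute.
We may therefore form the cobar complex
\[ \Xc_W:=\bigoplus_{0=U_0\subsetneq U_1\subsetneq\cdots\subsetneq U_k\subset W}\bar C_{U_1}\otimes_C\bar C_{U_2/U_1}\otimes_C\cdots\otimes_C\bar C_{U_k/U_{k-1}}\otimes_C C_{W/U_k}\,[-k]. \]
Its differential $d$ is the sum, with the usual signs, of the internal differential and of the maps $\Delta$ which insert one more subspace in the flag.
The summand with $k=0$ contains $C$ as a subcomplex.
The summands with $U_k=W$ form a subcomplex $\Xc_W^0$.

\begin{lemma}
\label{lem:flags}
Let $r=\dim W\geq1$.
\begin{enumerate}
\item The inclusion $C\to\Xc_W$ is a quasi-isomorphism.
\item In weights $\leq r$, the cohomology of $\Xc_W^0$ is a single copy of $\Lambda$, in weight $r$ and degree $2r$.
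For any basis $v_1,\dots,v_r$, it is generated by the class $\vartheta$ of $[v_1]\otimes[\bar v_2]\otimes\cdots\otimes[\bar v_r]\otimes1$, which does not depend on the basis.
\end{enumerate}
\end{lemma}
\begin{proof}
To (1).
Filter $\Xc_W$ by the subcomplexes $\sum_{\dim U\leq i}\Xc_U$.
By Lemma \ref{lem:support}(1), the associated graded is the direct sum over $U$ of the complexes obtained from $\Xc_U$ by replacing the last factor with $\bar C_{U/U_k}$.
For $U=0$ we get $C$.
For $U\neq0$, appending $U$ to the flag maps the terms with $U_k\neq U$ isomorphically onto those with $U_k=U$, so the complex is acyclic.

To (2).
Filtering by the weight in $C$ reduces us to showing that the cohomology of $\Xc_W^0\otimes_C\Lambda$, in all weights, is $\Lambda\vartheta$.
By Lemma \ref{lem:support}(2), it is the cohomology of a complex of weight $r$ which has $\bigoplus\St(U_1)\otimes\cdots\otimes\St(W/U_{k-1})$ in degree $r+k$.
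For $J\subset\{1,\dots,r-1\}$, let $F_J$ be the sum over the flags which omit exactly the dimensions in $J$.
Then $F_\emptyset$ is free on the complete flags.
Iterating $\Delta$ sends $[v_1]\cdots[v_r]$ to the alternating sum of the $r!$ complete flags spanned by the $v_i$.
Thus the basis in Lemma \ref{lem:support}(2) becomes the Solomon-Tits basis of apartments containing a given flag (see \cite{AB}, Chapter 4).
It follows that the $F_J$ embed in $F_\emptyset$, and that the differentials are the inclusions $F_J\subset F_{J\smallsetminus\{j\}}$, up to sign.

Fix a complete flag $\mathcal F_0$.
In each subquotient of $W$, use the basis attached to the flag induced by $\mathcal F_0$.
We obtain a basis of $F_J$ indexed by the complete flags $\mathcal F$ whose position relative to $\mathcal F_0$ has a descent at every $j\in J$.
The basis element attached to $\mathcal F$ is $\pm\mathcal F$ plus flags closer to $\mathcal F_0$.
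Now filter by the distance to $\mathcal F_0$.
The associated graded is a sum, over $\mathcal F$, of cubical complexes indexed by the subsets of the descent set of $\mathcal F$.
These are acyclic unless $\mathcal F=\mathcal F_0$, which gives one copy of $\Lambda$ in degree $2r$.
Finally, $F_{\{j\}}$ contains the difference of any two flags which differ only in dimension $j$, so all complete flags have the same class.
\end{proof}

Let $\deg:M_W\to\Lambda$ be zero on $M$ and equal to $1$ on each $[v]$, and let $\iota$ be contraction with $\deg$ on $C_W$.
Each $\theta_S(\deg)$ is $z_S$ or $0$, so $\iota$ anticommutes with $d$ by (T2).
It preserves the $C_U$ and is compatible with the $\spe_U$.
Hence it extends to $\Xc_W$ by the Leibniz rule, as an odd $C$-linear operator with $\iota^2=0$.

The group $\GL(W)$ acts on $\Xc_W$ and commutes with $d$ and $\iota$.
A scalar $u\in K^\times$ acts on $M_W$ by $x\mapsto x+\deg(x)[u]$, and by (T2) it acts trivially on $\Lfr_W$ in weights $\geq2$.
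Since $[u]^2=0$, we conclude that
\begin{equation}
\label{eq:scalar}
u\in\GL(W)\ \text{ acts on }\Xc_W\text{ as }\ 1+[u]\iota.
\end{equation}

\subsection{The Proof of Theorem \ref{thm:norms} -- Construction of the Cochains}

Take $W=E$, of dimension $r$, with $\beta_0,\dots,\beta_m$ acting by multiplication.
Let $R$ be the exterior algebra over $\Lambda[h,y]$ on generators $\eta_0,\dots,\eta_m$.
Here $h,y$ have degree $2$ and the $\eta_i$ have degree $1$; the weight of $h$ is $1$, and the other generators have weight $0$.
On $R\otimes\Xc_W$, define
\[ D:=d+h\iota+\sum_{i=0}^m\eta_i(\beta_i-1)+y(1+\beta_0+\cdots+\beta_0^{q-1})\frac{\partial}{\partial\eta_0}-y[u]\frac{\partial}{\partial h}. \]
Each summand has degree $1$, weight $0$ and square zero.
Only two pairs of summands fail to anticommute.
The pair involving $\eta_0$ has anticommutator $y(\beta_0^q-1)$, and the pair involving $h$ has anticommutator $-y[u]\iota$.
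These cancel by \eqref{eq:scalar}, so $D^2=0$.

Filter $R$ by giving $h$ and the $\eta_i$ filtration $1$, and $y$ filtration $2$.
The induced filtration is finite in each degree, and $D-d$ raises it by one.
By Lemma \ref{lem:flags}(1), the inclusion $R\otimes C\to R\otimes\Xc_W$ is a quasi-isomorphism.
By Lemma \ref{lem:flags}(2), the first page of the spectral sequence for $R\otimes\Xc^0_W$ in weight $r$ is spanned by $\vartheta$ in degree $2r$, and by the $\eta_i\vartheta$ in degree $2r+1$.
The differential of $\vartheta$ is $\sum\eta_i(\beta_i-1)\vartheta=0$.
So $\vartheta$ lifts to a unique class $\Theta\in\H^{2r}(R\otimes\Xc_W^0)$ of weight $r$.

Let $\chi\in R\otimes C$ be a cocycle of degree $2r$ and weight $r$ which represents the image of $\Theta$ in the cohomology of $R\otimes\Xc_W$.
It is a polynomial of degree $\leq r$ in $h$, and the coefficient of $h^r$ lies in $\Lambda$.
Formula \eqref{eq:whitney} below shows that this coefficient is $\pm1$.
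We may therefore expand
\[ \chi^{-1}\frac{\partial\chi}{\partial h}=\sum_{j\geq0}P_j\,h^{-j-1}, \]
where $P_j$ has degree $2j$ and weight $j$, and does not involve $h$.
On the graded-commutative algebra $R\otimes C$, the operator $D$ is the derivation $d+qy\,\partial/\partial\eta_0-y[u]\,\partial/\partial h$, which commutes with $\partial/\partial h$.
So the series above is a cocycle, and we get
\[ dP_j\equiv-j\,y\,[u]\,P_{j-1}\pmod q. \]
Let $c_i\in C$ be the coefficient of $y^i\eta_1\cdots\eta_m$ in $P_{m+i}$, with coefficients written on the left.
It has degree $m$ and weight $m+i$, and the congruence in (1) follows.
We have $dc_0=0$ because $c_0\in\bigwedge^mM$.

\subsection{The Proof of Theorem \ref{thm:norms} -- The Leading Term}

Let $K'$ be a Galois closure of $E|K$.
Choose a basis $v_1,\dots,v_r$ of $W\otimes_KK'$ with $\beta_iv_j=b_{ij}v_j$, so that $b_{ij}$ is the image of $\beta_i$ under the $j$-th embedding $E\to K'$.
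We claim that, after setting $y=\eta_0=0$ and passing to $\KM_*(K')\otimes\Q$,
\begin{equation}
\label{eq:whitney}
\pi(\chi)=\pm\prod_{j=1}^r(h+x_j),\qquad x_j:=\sum_{i=1}^m\eta_i[b_{ij}].
\end{equation}
Granting this, $\pi(P_m)$ becomes $\sum_j(-x_j)^m$, so $\pi(c_0)$ becomes $\pm m!\sum_j\{b_{1j},\dots,b_{mj}\}$.
The last sum is the image of $N_{E|K}\{\beta_1,\dots,\beta_m\}$.
Since $\km_m$ embeds in $\KM_m(K')\otimes\Q$, assertion (2) follows.

Setting $y=\eta_0=0$ is compatible with $D$.
Extension of scalars to $K'$ is too, because $\Delta_U$ kills the elements coming from $K$ unless $U$ is defined over $K$.
Both operations preserve $\vartheta$, and hence its unique lift $\Theta$.
So, to prove the claim, we may work over $K'$, with rational coefficients and with $D=d+h\iota+\sum_{i=1}^m\eta_i(\beta_i-1)$.

For $J\subset\{1,\dots,r\}$, put $v_J:=\prod_{j\in J}[v_j]$.
Let $\Yc\subset\Xc_W$ be the $C$-span of the tensors $v_{J_1}\otimes\cdots\otimes v_{J_k}\otimes v_J$ with pairwise disjoint index sets and nonempty $J_i$, each placed at the corresponding flag of coordinate subspaces.
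This subcomplex is stable under $\iota$ and the $\beta_i$.
The proof of Lemma \ref{lem:flags}(1) shows that $C\to\Yc$ is a quasi-isomorphism.
The tensor $[v_1]\otimes\cdots\otimes[v_r]\otimes1\in\Yc$ is killed by $d$, $\iota$ and each $\beta_i-1$, so it represents $\Theta$.

The standard map from the cobar complex of an exterior coalgebra to a Koszul complex gives
\[ \Yc\to\Yc':=\bigotimes_{j=1}^r\big(C\oplus C[v_j]\oplus C\xi_j\big),\qquad d[v_j]=\xi_j, \]
where the tensor product is over $C$.
It kills a tensor if some $J_i$ has two or more elements, and otherwise it replaces each $J_i=\{j\}$ by $\pm\xi_j$.
The map $C\to\Yc'$ is again a quasi-isomorphism.
So we may compute $\chi$ in $R\otimes\Yc'$, where $\Theta$ is represented by $\pm\xi_1\cdots\xi_r$.

On $\Yc'$ we have $\iota=\sum_j\iota_j$, with $\iota_j=\partial/\partial[v_j]$, and $\beta_i=\exp X_i$, with $X_i=\sum_j[b_{ij}]\iota_j$.
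The $X_i$ are nilpotent, and they commute with each other, with $d$ and with $\iota$.
The substitution $\eta_i\mapsto\eta_i(\exp X_i-1)/X_i$ is therefore an automorphism of $R\otimes\Yc'$.
It fixes $R\otimes C$ and $\xi_1\cdots\xi_r$, and it identifies $D$ with
\[ d+\sum_j(h+x_j)\iota_j. \]
This is the differential of a tensor product, and in the $j$-th factor it sends $[v_j]$ to $\xi_j+h+x_j$.
Hence $\xi_1\cdots\xi_r$ is cohomologous to $(-1)^r\prod_j(h+x_j)$.
This proves \eqref{eq:whitney}, and with it Theorem \ref{thm:norms}.

\section{Galois Groups}
\label{sec:galois}

In this section $K$ and $m$ are as in Theorem \ref{thm:main}, and we fix an isomorphism $\mu_{\ell^\infty}\cong\D$.
We use the norm residue theorem of Rost and Voevodsky \cite{Voe} in the following form.
For every field $K\subset E\subset K(\ell)$ and every power $q$ of $\ell$, cup products of Kummer classes give isomorphisms
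\begin{equation}
\label{eq:BK}
\KM_j(E)/q\cong\H^j(\Gc_E,\Z/q),\qquad \KM_j(E)\otimes_\Z\D\cong\H^j(\Gc_E,\D),
\end{equation}
under which norms correspond to corestrictions.
One may use $\Gc_E$ in place of the absolute Galois group because, by the same theorem, $K(\ell)$ has no higher cohomology with these coefficients.

\subsection{The Proof of Theorem \ref{thm:main} -- The Koszul Complex}

Let $\Gamma=\bigoplus_e\Gamma^e$ be the divided power algebra on $M$, with $\Gamma^e$ in degree $0$ and weight $e$.
We write $\gamma_e(u)$ for the $e$-th divided power of $[u]$.
The rule $d\gamma_e(u)=[u]\gamma_{e-1}(u)$ makes $C\otimes\Gamma$ and $\km_*\otimes\Gamma$ into complexes, and $\pi$ is a map of complexes between them.

\begin{proposition}
\label{prop:koszul}
For every $e\geq0$, the differential $\km_{m-1}\otimes\Gamma^{e+1}\otimes\D\to\km_m\otimes\Gamma^e\otimes\D$ is surjective.
\end{proposition}
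\begin{proof}
Since $M$ is flat, the Koszul complex $\bigwedge^*M\otimes\Gamma$ is a resolution of $\Lambda$.
Filter $C\otimes\Gamma$ by the total weight of the factors from $\Lfr_{\geq2}$.
The associated graded is $C(\Kfr)\otimes\bigwedge^*M\otimes\Gamma$, so the projection $C\otimes\Gamma\to C(\Kfr)$ is a quasi-isomorphism.
In each weight both sides are bounded complexes of flat modules.
By Theorem \ref{thm:cofree}, some integer $\kappa\neq0$ therefore kills $\H^m((C\otimes\Gamma)_{m+e}\otimes\D)$.

Let $u\in K^\times$, let $q$ be a power of $\ell$, and put $E:=K(\sqrt[q]{u})$.
For $\beta_1,\dots,\beta_m\in E^\times$, take $c_i$ as in Theorem \ref{thm:norms}, and put
\[ z:=\sum_{i=0}^e\frac{(m+e)!}{(m+i)!}\,c_i\,\gamma_{e-i}(u). \]
By Theorem \ref{thm:norms}(1), the sum $dz$ telescopes to $0$ modulo $q$.
So $z\otimes q^{-1}$ is a cocycle with coefficients in $\D$, and $\kappa z\otimes q^{-1}$ is a coboundary.
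Applying $\pi$, we find that
\begin{equation}
\label{eq:boundary}
\kappa\,(m+e)!\cdot x\otimes\gamma_e(u)\otimes q^{-1}
\end{equation}
lies in the image of the differential, for $x=N_{E|K}\{\beta_1,\dots,\beta_m\}$.

As $\cd\Gc_K\leq m$, the corestriction $\H^m(\Gc_E,\Z/q)\to\H^m(\Gc_K,\Z/q)$ is surjective.
By \eqref{eq:BK}, these norms generate $\km_m/q$.
So \eqref{eq:boundary} lies in the image for every $x\in\km_m$.
The integer $\kappa\,(m+e)!$ does not depend on $q$, and hence the image contains all of $x\otimes\gamma_e(u)\otimes\D$.
Finally, the elements $\gamma_e(u)$ span $\Gamma^e\otimes\Q$, and $\km_m\otimes\Gamma^e\otimes\D$ is a quotient of $\km_m\otimes\Gamma^e\otimes\Q$.
\end{proof}

\subsection{The Proof of Theorem \ref{thm:main} -- The Commutator Subgroup}

Write $\Gc=\Gc_K$ and $\Gc'=[\Gc,\Gc]$.
By Kummer theory, $T:=\Gc/\Gc'=\Hom(M,\Z_\ell)$ is a product of copies of $\Z_\ell$.
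Shapiro's lemma gives
\[ \H^m(\Gc',\D)=\H^m(\Gc,\Fun(T,\D)). \]
Let $\Phi_e\subset\Fun(T,\D)$ be the submodule killed by the $(e+1)$-st power of the augmentation ideal of $\Z_\ell[[T]]$.
Then $\Phi_{-1}=0$, and the $\Phi_e$ exhaust $\Fun(T,\D)$.
The quotient $\Phi_e/\Phi_{e-1}$ is the Pontryagin dual of the $e$-th completed symmetric power of $T$, so it is $\Gamma^e\otimes\D$ with trivial action.
For $\sigma\in T$, the map $\Phi_{e+1}/\Phi_e\to\Phi_e/\Phi_{e-1}$ induced by $\sigma-1$ is contraction with $\sigma$.
Under \eqref{eq:BK}, the connecting map
\[ \H^{m-1}(\Gc,\Phi_{e+1}/\Phi_e)\to\H^m(\Gc,\Phi_e/\Phi_{e-1}) \]
is therefore the differential of Proposition \ref{prop:koszul}, up to sign.
In particular it is surjective.

We show by induction on $e$ that every $x\in\H^m(\Gc,\Phi_e)$ vanishes in $\H^m(\Gc,\Phi_{e+1})$.
By surjectivity, some $x'$ in the image of $\H^{m-1}(\Gc,\Phi_{e+1}/\Phi_e)\to\H^m(\Gc,\Phi_e)$ agrees with $x$ in $\H^m(\Gc,\Phi_e/\Phi_{e-1})$.
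The class $x'$ vanishes in $\H^m(\Gc,\Phi_{e+1})$.
The difference $x-x'$ comes from $\H^m(\Gc,\Phi_{e-1})$, so it is zero by induction.
Passing to the limit, we obtain $\H^m(\Gc',\D)=0$.

By \eqref{eq:BK} for the field $K_1$, the group $\H^{m-1}(\Gc',\D)$ is divisible.
Hence $\H^m(\Gc',\Z/\ell)$ embeds in $\H^m(\Gc',\D)$, and it vanishes.
For a pro-$\ell$ group this means that $\cd\Gc'\leq m-1$ (see \cite{NSW}, Chapter III), which completes the proof of Theorem \ref{thm:main}.

\section{The Derived Series of a Function Field}
\label{sec:applications}

The hypotheses of Theorem \ref{thm:main} involve no finite generation, so the theorem can be applied to each of the fields $K_i$ in turn.

\begin{theorem}
\label{thm:function-fields}
Let $K$ be a field of characteristic $p>0$, with $p\neq\ell$ and $\mu_{\ell^\infty}\subset K$, and suppose that $\cd\Gc_K\leq m$ for some $m\geq1$.
This holds, for instance, if $K$ has transcendence degree $\leq m$ over an algebraically closed field or over $\F_p(\mu_{\ell^\infty})$.
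Then:
\begin{enumerate}
\item $\cd\Gc_{K_i}\leq m-i$ for $0\leq i\leq m-1$.
\item $\Gc_{K_{m-1}}$ is a free pro-$\ell$ group.
\item For every field $K_{m-1}\subset L\subset K(\ell)$, the Brauer group of $L$ has no $\ell$-torsion, and $\KM_j(L)$ is $\ell$-divisible for all $j\geq2$.
\end{enumerate}
\end{theorem}
\begin{proof}
The two kinds of base field have $\ell$-cohomological dimension $0$.
An extension $K$ of transcendence degree $\leq m$ thus has $\H^{m+1}(K,\Z/\ell)=0$, and so $\cd\Gc_K\leq m$.
Assertion (1) follows from Theorem \ref{thm:main} by induction, and (2) is the case $i=m-1$.
Subgroups of free pro-$\ell$ groups are free, so (3) follows from \eqref{eq:BK}.
\end{proof}

The description of the abelian-by-central quotient in \cite{Top} rests on identifying the invariants of a Kummer module with a group of Steinberg relations.
For surfaces, we can now compute the higher cohomology of the Kummer module of $K_1$ in the same terms.

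\begin{corollary}
Let $K$ be as in Theorem \ref{thm:function-fields} with $m=2$, and let $q$ be a power of $\ell$.
Then, for all $i\geq0$, one has
\[ \H^i(\Gal(K_1|K),K_1^\times/q)\cong\ker\Big(\textstyle\bigwedge^{i+2}(K^\times/q)\to\KM_{i+2}(K)/q\Big). \]
\end{corollary}
\begin{proof}
Since $\Gc_{K_1}$ is free, the Hochschild-Serre spectral sequence for $\Gc_K\to T$ with coefficients in $\Z/q$ has two rows.
The inflation maps $\bigwedge^j(K^\times/q)=\H^j(T,\Z/q)\to\H^j(\Gc_K,\Z/q)$ are surjective by \eqref{eq:BK}.
So the differential $d_2$ maps $\H^i(T,K_1^\times/q)$ isomorphically onto the kernel of inflation in degree $i+2$.
\end{proof}

\begin{remark}
\label{rem:limits}
Two things separate Theorem \ref{thm:main} from the full conjecture.
First, Proposition \ref{prop:koszul} needs every class to be a norm from $K(\sqrt[q]{u})$, which in general holds only in the top degree.
This is why we lower the dimension by only one at each step.
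Second, we use positive characteristic in exactly one place, Proposition \ref{prop:Z}(4).
Thus the conclusion of Theorem \ref{thm:main} would hold in characteristic $0$ for any field satisfying the conclusion of Theorem \ref{thm:cofree}.
We do not know whether $\mathbb C(x,y)$ is such a field.
\end{remark}

\appendix
\section{Symbol Calculations}
\label{sec:appendix}

This appendix contains the proof of Proposition \ref{prop:Z}.
For $a_0,\dots,a_{n+1}\in K$, put $m_{ij}:=[a_i-a_j]$, with our convention $[0]=0$.
Define tensors in $M^{\otimes n}$ by $\mathbb I(a_0;a_1):=1$ and
\[ \mathbb I(a_0;a_1,\dots,a_n;a_{n+1}):=\sum_{i=1}^n\mathbb I(a_0;a_1,\dots,\widehat{a_i},\dots,a_n;a_{n+1})\otimes(m_{i,i+1}-m_{i,i-1}). \]
For $n\geq1$, let $I(a_0;a_1,\dots,a_n;a_{n+1})$ be the image of this tensor in $\cfr(M\otimes\Q)$.

For complex variables $a_i$, the recursion is the differential equation of the iterated integral of the forms $dt/(t-a_i)$ from $a_0$ to $a_{n+1}$, and $\mathbb I$ is the symbol of that integral (\cite{Gon01}, \S2).
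In particular, with the $m_{ij}$ regarded as indeterminates, $\mathbb I$ is an integral linear form on the enveloping algebra of $\tfr_{\{0,\dots,n+1\}}$.
By (T3), $I$ is then a symbol of the set of values of the $a_i$, so it lies in $\Lfr$.
Composition of paths and the coproduct formula (\cite{Gon05}, Theorem 1.2) give
\begin{align}
I(a;\mathbf b;a'')&=I(a;\mathbf b;a')+I(a';\mathbf b;a''),\label{eq:path}\\
\delta I(a_0;a_1,\dots,a_n;a_{n+1})&=\sum I(a_0;\dots,a_i,a_j,\dots;a_{n+1})\wedge I(a_i;a_{i+1},\dots,a_{j-1};a_j).\label{eq:coproduct}
\end{align}
Here $\mathbf b$ is any nonempty tuple, and the sum is over $0\leq i<j\leq n+1$ with $2\leq j-i\leq n$.
These are identities in the indeterminates $m_{ij}$, so they remain true when some points coincide.

By \eqref{eq:path}, $I$ vanishes when its endpoints are equal.
It is invariant under translating all points.
For $n\geq2$ it is also invariant under scaling all points, by (T2).
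Writing $0^k$ for a string of $k$ zeros, we have $\mathbb I(0;0^k;a)=[a]^{\otimes k}$, so $I(0;0^k;a)$ vanishes in $\Kfr$.

For $w=(x_1,n_1)\cdots(x_k,n_k)$, put $b_i:=(x_i\cdots x_k)^{-1}$ and $b_{k+1}:=1$, and define
\[ Z_e(w):=(-1)^{k-1}I(0;0^e,b_1,0^{n_1-1},\dots,b_k,0^{n_k-1};1). \]

\begin{proof}[Proof of Proposition \ref{prop:Z}]
To (1).
We first check that the elements $I$ span $\Lfr$.
Let $S$ be a nonempty finite subset of $K$, let $b\notin S$, and let $a_0,\dots,a_n\in S$.
On the free ideal of $\tfr_{S\cup\{b\}}$ in (T1), the form $I(a_0;a_1,\dots,a_n;b)$ is the coefficient of the word $t_{a_1b}\cdots t_{a_nb}$.
These coefficients span the dual of the ideal, and a form which vanishes on the ideal comes from $\tfr_S$.
Induction on the size of $S$ gives the assertion.

Now let $n\geq2$.
Apply \eqref{eq:path} with the point $a_1$, and translate $a_1$ to $0$.
This writes any $I$ as a difference of two elements of the form $I(0;0,a'_2,\dots,a'_n;a')$.
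Such an element vanishes if $a'=0$ or if all the $a'_i$ are zero.
Otherwise we scale $a'$ to $1$, and obtain $\pm Z_e(w)$ with $e\geq1$.

To (2).
First let the letters $x_i$ of $v$ and $w$ be independent complex variables.
Expanding the integrand in geometric series shows that the coefficient of $s^e$ in
\[ \sum_{0<j_1<\cdots<j_k}\ \prod_{i=1}^k\frac{x_i^{j_i}}{(j_i+s)^{n_i}} \]
is $(-1)^k$ times the regularized iterated integral occurring in $Z_e(w)$.
These series multiply by the quasi-shuffle rule.
The symbol of a function is determined by the function \cite{Che}, and the symbol of a product is a shuffle product.
So $Z_e(v*w)=0$ holds in the cofree Lie coalgebra on the independent elements $[x_i]$ and $[1-x_J]$, where $x_J=\prod_{i\in J}x_i$.

Now substitute elements of $K^\times$ for the $x_i$, sending $[1-x_J]$ to $0$ when $x_J=1$.
In each term, $[b_i-b_j]=[b_i]+[1-b_j/b_i]$ receives its intended value, except that it becomes $[b_i]$ instead of $0$ when $b_i=b_j$ in $K$.
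Let $S$ be the set of generic points $\{0,b_1,\dots,b_{k+1}\}$, and let $f$ send each point to its value in $K$.
The discrepancy changes $\theta_S(\sigma)$ by a combination of the elements $z_{f^{-1}(c)}$.
These are central in the image of the map (T3), which contains all the $\theta_S(\sigma)$.
So the discrepancy has no effect in weights $\geq2$.

To (3).
Apply \eqref{eq:coproduct} to $Z_e(w)$, so that $a_0=\cdots=a_e=0$ and $a_{e+1}=b_1$.
If $i>e$, the first factor is $\pm Z_e(v)$ for some word $v$, and the term lies in $\Kfr^{(e)}\wedge\Kfr$.
Suppose that $i\leq e$.
If $a_j=0$ or $j=e+1$, the second factor vanishes in $\Kfr$.
If $j=n+1$, the first factor does.
In the remaining terms, $j$ is the position of $b_{s+1}$ for some $1\leq s<k$.
Write $w=w'w''$, where $w'$ has $s$ letters.
If $i=e$, the first factor is $\pm Z_e(w'')$.
If $i=0$, the second factor is $\pm Z_e(w')$, after scaling $b_{s+1}$ to $1$.
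Both of these terms lie in $\Kfr^{(e)}\wedge\Kfr$.
For $0<i<e$, the same scaling shows that the term contributes $Z_{e-i}(w')\wedge Z_i(w'')$, as required.

To (4).
Replacing $w$ by $\varphi w$ raises all points to the $p$-th power.
In characteristic $p$ we have $[a^p-b^p]=p[a-b]$, so a symbol of weight $|w|+e$ is multiplied by $p^{|w|+e}$.
\end{proof}

\end{document}
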